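# Values of a quadratic polynomial with a prescribed number of prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an irreducible quadratic polynomial with positive leading coefficient and no fixed prime divisor. We prove unconditionally that, for every $r\ge100$, the value $f(n)$ is infinitely often a product of exactly $r$ distinct primes. The residue class of each prime can be prescribed, subject only to the necessary congruence conditions. This breaks the parity barrier for each individual quadratic polynomial. We deduce a sharp answer to a question of Calegari, and we determine the primes that can divide all the totients $\varphi(f(n))$.

## 1. Introduction

Throughout, $f\in\mathbb Z[x]$ is quadratic and irreducible over $\mathbb Q$, with leading coefficient $a>0$ and discriminant $\Delta$. We put $K=\mathbb Q(\sqrt\Delta)$ and let $w_K\in\{2,4,6\}$ be the number of roots of unity in $K$.

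Following Venkataramana [V], Brüdern and Soundararajan [BS] studied $\mathcal G(f)=\gcd\{\varphi(f(n)):n\in\mathbb N\}$. For primitive $f$ they proved that $\mathcal G(f)$ is at most an unspecified absolute constant, and that $\mathcal G(f)\mid w_K^2$ under Schinzel's Hypothesis H. Answering a question of Calegari for large moduli, they showed that if $f$ has no fixed prime divisor and $h$ is sufficiently large, then infinitely many $f(n)$ have no prime factor $\equiv1\pmod h$.

The underlying problem is to control all the prime factors of $f(n)$. For small $h$ it meets the parity barrier of sieve theory: if $16n^2+1$ has no prime factor $\equiv 1\pmod 8$, then its number of prime factors is even.

The best previous results on the factorization of $f(n)$ that I know of are these.

* Iwaniec [Iw] and Lemke Oliver [LO] proved that $f(n)$ infinitely often has at most two prime factors, when $f$ has no fixed prime divisor. Their method cannot decide between one and two. To my knowledge, for no specified pair $(f,r)$ was $f(n)$ known to have exactly $r$ prime factors infinitely often.
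* Parity has been broken on average over $f$. Grimmelt, Merikoski, Pandey and Pascadi [GMPP] find primes $n^2+h\le X$ for almost all $h\le X^{2/5}$. They note that their method gives products of exactly $r\ge2$ primes, and $X^\varepsilon$-smooth values, for almost all $h\le X^{1/3+\varepsilon}$.
* Chowla, and Cassaigne, Ferenczi, Mauduit, Rivat and Sárközy, conjectured that the Liouville function $\lambda(f(n))$ changes sign infinitely often. This was known for special families, including $n^2+d$ [BCG, Sr]; see [Te].
* Harman [Ha] showed that $n^2+1$ is $n^{4/5+\varepsilon}$-smooth for a positive proportion of $n$. Bober, Fretwell, Martin and Wooley [BFMW] constructed a sparse infinite set of $n$ for which $f(n)$ is $n^\varepsilon$-smooth.

Our main result is the following.

**Theorem 1.** *Let $f$ be primitive, let $q$ be a positive multiple of $2\Delta$, and let $s\ge1$ and $r\ge50(s+1)$ be integers. Let $n_0\in\mathbb Z$, and let $b_1,\dots,b_r$ be positive integers coprime to $q$ with*
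$$\Big(\frac{\Delta}{b_i}\Big)=1\quad(1\le i\le r),\qquad b_1\cdots b_r\equiv f(n_0)\pmod q.$$
*For all large $N$ there are $\gg N(\log N)^{-2s-3}$ positive integers $n\le N$ with $n\equiv n_0\pmod q$ such that*
$$f(n)=p_1\cdots p_r,$$
*where the $p_i$ are distinct primes, $p_i\equiv b_i\pmod q$ and $p_i\le N^{1/s}$.*

Both conditions on the $b_i$ are clearly necessary.

**Corollary 2.**

*(a) If $f$ has no fixed prime divisor and $r\ge100$, then $f(n)$ is a product of exactly $r$ distinct primes for $\gg N/(\log N)^5$ integers $n\le N$.*

*(b) For every $f$, each sign of $\lambda(f(n))$ occurs for $\gg N/(\log N)^5$ integers $n\le N$.*

*(c) For every $f$ and $\varepsilon>0$, the value $f(n)$ is $N^\varepsilon$-smooth for at least $N/(\log N)^{O_\varepsilon(1)}$ integers $n\le N$, when $N$ is large.*

**Corollary 3.**

*(a) If $f$ has no fixed prime divisor and $h\nmid w_K$, then infinitely many $f(n)$ have no prime factor $\equiv1\pmod h$.*

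*(b) If $f$ is primitive, then $\mathcal G(f)\mid w_K^{101}$. Thus $\mathcal G(f)$ is a power of $2$, except that $3$ may divide it when $K=\mathbb Q(\sqrt{-3})$.*

The range of $h$ in (a) is sharp: if $h\mid w_K$, all but finitely many prime divisors of values of $f$ are $\equiv1\pmod h$. In particular, Calegari's question about $n^2+1$ and primes $\equiv1\pmod{2^m}$ has a positive answer for every $m\ge3$. Indeed, $n^2+1$ is infinitely often a product of $100$ primes, all $\equiv5\pmod 8$. Both primes in (b) occur [BS, Examples 2 and 3].

We do not treat $r<100$, and the counts above are smaller than the conjectured ones by powers of $\log N$. The values we construct have some very small prime factors. Venkataramana's question for irreducible polynomials of degree at least three is not settled here.

**Method and credit.** The heart of the paper is Proposition 7, a bilinear estimate for a determinant equation in $K$.

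Dilating a correlation by a prime and then removing the resulting divisibility condition is Tao's idea [Ta]. Its spectral form is due to Helfgott and Radziwiłł [HR] and Pilatte [Pi]. For linear correlations, arbitrary logarithmic savings come from OpenAI's weighted dilation graphs, described and applied by Walsh [Wa]. As I recall it, the comparison of a determinant graph with random lines modulo primes also comes from that work on shifted primes.

We use no theorem from these papers. We remove the divisibility condition by a short argument that combines the slow growth of a group of smooth numbers with the matrix Bernstein inequality. The remaining sum is handled with ideas of Matomäki and Radziwiłł [MR] and of Duke, Friedlander and Iwaniec [DFI].

## 2. Notation and quoted results

Until Section 9, $f$ is primitive. Write $af(n)=(an+\omega)(an+\bar\omega)$, with $\omega\in K$ an algebraic integer. Put
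$$\mathcal O=\mathbb Z[\omega],\qquad \ell(z)=\frac{z-\bar z}{\omega-\bar\omega},$$
so that $\ell(n+h\omega)=h$.

### Lattices

A *lattice* is an invertible fractional $\mathcal O$-ideal. All named lattices are fixed, and implied constants may depend on them. For $x$ in a lattice $\mathfrak b$, which will be clear from the context, put
$$x^\vee=\bar x/\operatorname{Nm}\mathfrak b\in\mathfrak b^{-1},\qquad \nu(x)=xx^\vee.$$
Then $\nu$ is an integral quadratic form on $\mathfrak b$, and $\nu(xy)=\nu(x)\nu(y)$ in the product lattice.

The form $\ell(xw)$ is a perfect pairing $\mathfrak b\times\mathfrak b^{-1}\to\mathbb Z$, and $\ell(x^\vee x')$ is the determinant of $(x,x')$ in a suitable basis of $\mathfrak b$. Thus the pairs $(x,w)$ with $\ell(xw)=1$ are identified linearly with $\mathrm{SL}_2(\mathbb Z)$. Call $x$ *primitive* if $x\notin p\mathfrak b$ for every prime $p$. For primitive $x$ and $h\in\mathbb Z$,
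$$\{w\in\mathfrak b^{-1}:\ell(xw)=h\}=w_0+\mathbb Zx^\vee\quad\text{for some }w_0.\tag{1}$$

We write $x\equiv x_0\ (d)$ for $x-x_0\in d\mathfrak b$. The class is *reduced* if $(\nu(x_0),d)=1$. There are $\Phi(d)=|(\mathcal O/d\mathcal O)^\times|$ reduced classes.

Call $\pi\in\mathfrak b$ *prime* if $p=\nu(\pi)$ is a rational prime not dividing $2a\Delta$. Then $\mathfrak p=\pi\mathfrak b^{-1}$ is a prime ideal above the split prime $p$. The letters $\pi,p,\mathfrak p$ always correspond in this way. For $x$ in a lattice $\mathfrak b'$, we write $\mathfrak p\mid x$ if $x\in\mathfrak p\mathfrak b'$.

At a large prime $p$, all our lattices agree locally with $\mathcal O$. They therefore reduce to the same plane $\mathcal O/p\mathcal O\cong\mathbb F_p^2$, in which $\mathfrak p$ is a line.

### Polar coordinates

Write $K\otimes\mathbb R=\mathbb R+\mathbb Rj$, where $j=(\omega-\bar\omega)/\sqrt{|\Delta|}$, so that $j^2=\pm1$. For $z=\rho e^{j\vartheta}$ with $\rho>0$ and $|\vartheta|<1$, put $|z|=\rho$ and $\arg z=\vartheta$. Then
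$$\ell(z)=2|\Delta|^{-1/2}|z|\operatorname{sn}(\arg z),\tag{2}$$
where $\operatorname{sn}=\sin$ if $\Delta<0$ and $\operatorname{sn}=\sinh$ if $\Delta>0$. Consequently, distinct primitive elements with $|x|\asymp T$ have arguments $\gg T^{-2}$ apart.

We write $x\sim T$ if $|x|\asymp T$ and $|\arg x|\le1/100$. A *cutoff* is a fixed smooth function with values in $[0,1]$ and compact support in the cone $|\arg z|<1/10$. For $\tau=(t,m)\in\mathbb R^2$, put
$$\chi_\tau(z)=|z|^{\mathrm it}e^{\mathrm im\arg z}.$$
By Fourier inversion, a cutoff is an integral of the $\chi_\tau$ against a rapidly decreasing function of $\tau$, on the cone $|\arg z|<1$. We call this *expanding* the cutoff.

Let $Y\to\infty$ and $L=\log Y$. The letter $A$ denotes an arbitrarily large constant, and its different occurrences may be chosen independently. The symbol $*$ denotes multiplicative convolution. For a function $\beta$ on a lattice, put
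$$\widehat\beta(\tau)=\sum_{x\equiv x_0\,(d)}\beta(x)\chi_\tau(x).$$
We suppress the residue class. **Every estimate for such a transform is uniform over all classes with $d\le L^A$.** We call $\beta$ *uniform at scale $T$* if it is bounded, is supported on $x\sim T$, and satisfies
$$\widehat\beta(\tau)\ll T^2L^{-A}\qquad(|\tau|\le Y^3).$$

### Quoted results

We use Weil's bound for Kloosterman sums and the fundamental lemma of the sieve [IK, Corollary 11.12 and Lemma 6.3], Hecke's equidistribution theorem for primes in fixed sectors and classes, and the following results.

**Mean values** [MV]. If the real numbers $\theta_i$ are $\delta$-separated and $J$ is an interval, then
$$\int_J\Big|\sum_i a_ie^{\mathrm im\theta_i}\Big|^2dm\ll(|J|+\delta^{-1})\sum_i|a_i|^2.\tag{3}$$

**Van der Corput's test** [Ti, Theorem 5.13]. Let $i\ge2$ and $\kappa=2^{i-1}$. If $0<\lambda\le|g^{(i)}|\le h\lambda$ on an interval of length $U\ge1$, then the exponential sum with real phase $g$ over that interval is
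$$\ll h^{2/\kappa}U\lambda^{1/(2\kappa-2)}+U^{1-2/\kappa}\lambda^{-1/(2\kappa-2)}.\tag{4}$$

**Matrix Bernstein inequality** [Tr, Theorem 1.4]. Let $M_i$ be independent Hermitian $B\times B$ matrices of mean zero, with $\|M_i\|\le U$ and $\|\sum\mathbb EM_i^2\|\le V$. Then $\mathbb P(\|\sum M_i\|\ge t)\le2B\exp(-t^2/(2V+2Ut/3))$. Integration gives, for $k\ge1$ and an absolute constant $C$,
$$\mathbb E\Big\|\sum M_i\Big\|^{2k}\le B\big(C\sqrt{kV}+CkU\big)^{2k}.\tag{5}$$

**Zero-free region** [Co, Theorem 2]. Let $V$ be large. A Hecke $L$-function of $K$ with modulus $\mathfrak m$ and archimedean frequency at most $V$ has no zero of height at most $V$ with real part at least
$$1-c_K/\max\{\log\operatorname{Nm}\mathfrak m,\ (\log V)^{2/3}(\log\log V)^{1/3}\},$$
apart from a possible real zero for a real character. Such a zero is at most $1-c_{K,\varepsilon}(\operatorname{Nm}\mathfrak m)^{-\varepsilon}$, by Siegel's theorem for $K$ [Fo].

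## 3. Three standard lemmas

**Lemma 4.** *Let $X,M,Q\ge1$. Suppose $F:\mathbb R^4\to\mathbb C$ is supported in $[-M,M]^4$, and its derivatives of order at most $4$ are bounded by $M$. Let $g:\mathrm{SL}_2(\mathbb Z/Q)\to\mathbb C$ satisfy $|g|\le1$ and have mean $g_0$. Then, with $C$ absolute,*
$$\sum_{\gamma\in\mathrm{SL}_2(\mathbb Z)}(g(\gamma)-g_0)F(\gamma/X)\ll(MQ)^CX^{7/4}.$$

*Proof.* In this proof we suppress fixed powers of $MQ$. It suffices to show that the sum of $F(\gamma/X)$ over $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\equiv\gamma_0\pmod Q$ is independent of $\gamma_0$, up to $O(X^{7/4})$. By the divisor bound, the terms with $|c|\le X^{2/3}$ contribute $O(X^{5/3+\varepsilon})$.

Fix a larger $c\equiv c_0\pmod Q$. Write $|c|=c_1c_2$, with $c_1\mid Q^\infty$ and $(c_2,Q)=1$. We must sum
$$F_c(a,d)=F\big((a,(ad-1)/c,c,d)/X\big)$$
over $(a,d)\equiv(a_0,d_0)\pmod Q$ with $ad\equiv1+b_0c\pmod{Qc}$. These conditions define $c_1\varphi(c_2)$ classes modulo $Qc$, because each $d\equiv d_0\pmod Q$ coprime to $c$ determines $a$ modulo $Qc$.

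Apply Poisson summation modulo $Q|c|$. The fourth derivatives of $F_c$ are $O(|c|^{-4})$, so its Fourier transform at $(h,h')/(Qc)\ne0$ is $\ll X^2(|h|+|h'|)^{-4}$. By Weil's bound modulo $c_2$, the complete sum is $\ll c_1c_2^{1/2+\varepsilon}(|h|+|h'|)^{1/2}$. The nonzero frequencies therefore contribute
$$\ll X^2\sum_{|c|>X^{2/3}}c_1^{1/2}|c|^{-3/2+\varepsilon}\ll X^{5/3+\varepsilon}.$$

The zero frequency contributes
$$Q^{-2}\sum_{c\equiv c_0\,(Q),\ |c|>X^{2/3}}\frac{\varphi(c_2)}{c_2}\cdot\frac1{|c|}\iint F_c.$$
The function $|c|^{-1}\iint F_c$ is $O(X^2/|c|)$ and has derivative $O(X^2/c^2)$. Also $\varphi(c_2)/c_2=\sum_{e\mid c,\,(e,Q)=1}\mu(e)/e$. Its sum over $0<c\le U$ in any class modulo $Q$ is thus $C_QU+O(\log 2U)$, with $C_Q$ independent of the class. Partial summation finishes the proof. ∎

**Lemma 5.** *Fix $\varepsilon>0$ and a cutoff $\psi$. There are $\delta,C>0$ such that, for $Y^\varepsilon\le T\le Y$ and $|\tau|\le Y^3$,*
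$$\sum_{x\in\mathfrak b,\ x\equiv x_0\,(d)}\psi(x/T)\chi_\tau(x)=\frac1{d^2\operatorname{covol}\mathfrak b}\int\psi(x/T)\chi_\tau(x)\,dx+O(d^CT^{2-\delta}).$$
*The integral is $\ll T^2(1+|\tau|)^{-2}$.*

*Proof.* The last claim follows by integration by parts in polar coordinates. For the first, we may assume that $d$ is at most a very small power of $T$. If $|\tau|\le T^{1/2}$, compare the sum directly with the integral.

Otherwise, split the sum along lines $x=\xi(1+j\eta)$ with $\xi\asymp T$ fixed. On each line, $\eta$ runs through a progression of step $\asymp d/T$, and the phase $g(\eta)$ satisfies
$$g'(\eta)=\frac{m-j^2t\eta}{1-j^2\eta^2}.$$
Choose $i$ with $T^{-3/2}<|\tau|T^{-i}\le T^{-1/2}$, so that $2\le i\ll1$. The function $(1-j^2\eta^2)^ig^{(i)}(\eta)$ is a polynomial of degree at most $i$, depending linearly and injectively on $\tau$. Hence, for small $\delta_1>0$, we have $|\tau|T^{-\delta_1}\le|g^{(i)}|\ll|\tau|$ outside $O(1)$ intervals of total length $O(T^{-\delta_1/i})$. Estimate those intervals trivially. On the rest, (4) and partial summation save a power of $T$. ∎

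Call $x$ *rough* if $\nu(x)$ has no prime factor at most $e^{\sqrt L}$.

**Lemma 6.** *Fix a multiple $q$ of $2a\Delta$, lattices $\mathfrak b_1,\dots,\mathfrak b_s$, and reduced classes $x_i\ (q)$ in them. Let $\psi$ be a cutoff supported in $|\arg z|\le1/(100s)$, and let $\Psi$ be its $s$-fold multiplicative convolution. For $Y^{1/2}\le T\le Y$, let $\Theta$ be the convolution of the $s$ functions*
$$L^{-1}\log\nu(x)\,\psi(x/T^{1/s})\,\mathbf 1[x\in\mathfrak b_i\text{ prime},\ x\equiv x_i\ (q)].$$
*There is $C_Y\asymp L^{1/2-s}$ such that $\Theta-\Theta^\sharp$ is uniform at scale $T$, where*
$$\Theta^\sharp(x)=C_Y\Psi(x/T)\,\mathbf 1[x\in\mathfrak b_1\cdots\mathfrak b_s\text{ rough},\ x\equiv x_1\cdots x_s\ (q)].$$

*Proof.* Both functions are bounded. We may assume $q\mid d$. For a reduced class $x_0\ (d)$ in $\mathfrak b_i$, and $U=T^{1/s}$, the prime number theorem takes the form
$$\sum_{\substack{x\equiv x_0\,(d)\\x\text{ prime}}}\log\nu(x)\,\psi(x/U)\chi_\tau(x)=\frac{C_i}{\Phi(d)}\int\psi(x/U)\chi_\tau(x)\,dx+O(U^2L^{-A}),\tag{6}$$
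with fixed $C_i>0$.

To obtain (6), split the class into a fixed number of classes modulo $d\Delta\mathfrak b_i\mathcal O_K$. Sum the weight over associates and expand it in Hecke characters modulo $d\Delta$. The coefficients have total mass $L^{O(1)}$ and decay rapidly away from frequency $\tau$, so only frequencies below $Y^4$ matter. The usual contour shift, with the zero-free region above, saves $\exp(-L^{1/4})$ for each character, apart from the pole and a possible exceptional zero. The pole gives the main term. Siegel's theorem bounds the contribution of the exceptional zero.

Multiply the formulas (6). For a reduced class $x_0\ (d)$ lying over $x_1\cdots x_s\ (q)$, we get
$$\widehat\Theta(\tau)=\frac{CL^{-s}}{\Phi(d)}\int\Psi(x/T)\chi_\tau(x)\,dx+O(T^2L^{-A}),$$
with fixed $C>0$. On other classes both $\Theta$ and $\Theta^\sharp$ vanish.

To evaluate $\widehat{\Theta^\sharp}$, take upper and lower fundamental-lemma weights whose level is a small power of $T$. Replace the roughness condition by the upper weight and apply Lemma 5. The error made is bounded by the difference of the two weights, whose sum is $O(T^2e^{-c\sqrt L})$ by Lemma 5 with $\tau=0$. We obtain the same formula as for $\widehat\Theta$, with $CL^{-s}$ replaced by
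$$\frac{C_Y}{\operatorname{covol}(\mathfrak b_1\cdots\mathfrak b_s)}\prod_{p\le e^{\sqrt L}}\frac{\Phi(p)}{p^2}\asymp C_YL^{-1/2}.$$
Choose $C_Y$ so that the main terms agree. ∎

## 4. The main estimate

Fix $\varepsilon_0>0$ smaller than a suitable absolute constant. Put
$$k=\lceil L^{4/5}\rceil,\quad W=\prod_{p\le k}p,\quad P=\exp(L^{1/10}),\quad T_1=Y^{\varepsilon_0},\quad T_2=Y/T_1,$$
and let $L^2\le Z\le L^{O(1)}$. Note that $(PZ)^{O(k)}=Y^{o(1)}$.

**Proposition 7.** *Let $\mathfrak c,\mathfrak d,\mathfrak u,\mathfrak v_1,\mathfrak v_2$ be lattices with product $\mathcal O$. Suppose that:*

* *$\mathcal C\subset\mathfrak c$ is a set of elements $c\sim Z$ whose values $\nu(c)$ are distinct and $k$-smooth;*
* *$\mathcal P\subset\mathfrak d$ is a set of primes $\pi\sim\sqrt P$ whose values $\nu(\pi)$ are distinct;*
* *$\alpha$ is a bounded function on $\mathfrak u$, supported on $u\sim Y/\sqrt P$ with $(\nu(u),W)=1$;*
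* *$\beta_1$ is a bounded function on $\mathfrak v_1$, supported on primes $v_1\sim T_1$;*
* *$\beta_2$ is a function on $\mathfrak v_2$ that is uniform at scale $T_2$, and on its support $\nu(v_2)$ has no prime factor at most $\sqrt P$ and none in $\nu(\mathcal P)$.*

*Then*
$$\Sigma:=\sum_{c\in\mathcal C}\sum_{\pi\in\mathcal P}\sum_{\ell(c\pi uv_1v_2)=1}\alpha(u)\beta_1(v_1)\beta_2(v_2)\ll ZY^2\cdot L^{7/20}Z^{-1/8}.$$

We first reduce this to two lemmas. Put $\mathfrak v=\mathfrak v_1\mathfrak v_2$ and $\beta=\beta_1*\beta_2$. The function $\beta$ is bounded, since each $v$ has $O(1)$ prime divisors $v_1\sim T_1$. We shall repeatedly use the following fact:
$$\text{if }c\in\mathcal C\text{ and }(\nu(z),W)=1,\text{ then }cz\text{ determines }c\text{ and }z.\tag{7}$$
Indeed, $\nu(c)$ is the $k$-smooth part of $\nu(cz)$.

Functions are extended by zero off their lattices. For $x\in\mathfrak d\mathfrak u$, define
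$$G(x)=\frac{\psi_0(x/Y)}Z\,\mathbf 1[(\nu(x),W)=1]\sum_{c\in\mathcal C}\sum_{\ell(cxv)=1}\beta(v).$$
Here $\psi_0$ is a cutoff supported in $|\arg z|\le3/100$ and equal to $1$ at all the relevant points $\pi u/Y$. By (1) and (7), $G$ is bounded and supported on primitive elements.

We have $\Sigma=Z\sum_u\alpha(u)\sum_\pi G(\pi u)$. Apply Cauchy–Schwarz in $u$. The diagonal terms sum to $O(Y^2)$. The off-diagonal sum is four times the average, over partitions $\mathcal P=I\sqcup I'$, of
$$\Sigma_1=\sum_{\pi\in I}\sum_{\pi'\in I'}\sum_{u\in\mathfrak u}G(\pi u)\overline{G(\pi'u)}.$$
Thus, for some partition, which we now fix,
$$|\Sigma|^2\ll Z^2Y^2P^{-1}(Y^2+|\Sigma_1|).\tag{8}$$

Next we dilate. Put
$$X=Y\sqrt P,\qquad\Lambda=\mathfrak d^2\mathfrak u,\qquad\Lambda'=\mathfrak d^{-1}\mathfrak v,$$
so that $\mathfrak c\Lambda\Lambda'=\mathcal O$. Let $\mathcal X\subset\Lambda$ and $\mathcal Y\subset\Lambda'$ be the sets of primitive elements with $\nu$ coprime to $W$. Let $\psi_1$ be a cutoff equal to $1$ at all points $\pi^\vee v/X$ with $\beta(v)\ne0$. For $\pi\in\mathcal P$, define a finitely supported matrix on $\mathcal X\times\mathcal Y$ by
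$$S_\pi(x,y)=\frac1Z\,\psi_0\Big(\frac x{\pi Y}\Big)\psi_1\Big(\frac yX\Big)\,\#\{c\in\mathcal C:\ell(cxy)=p\}.$$
By (1) and (7), its row and column sums are $O(1)$.

Let $E_\pi$ be multiplication by $\mathbf 1[\mathfrak p\mid x]$, and put $\beta_\pi(y)=\beta(y/\pi^\vee)$. Since $\pi\pi^\vee=p$, and $p\nmid\nu(v)$ on the support of $\beta$,
$$G(x/\pi)=(E_\pi S_\pi\beta_\pi)(x)\qquad(x\in\mathcal X).$$
Define
$$H(x)=\sum_{\pi'\in I'}G(x/\pi')\qquad(x\in\Lambda).$$
Each relevant $x$ is divisible by $O(L)$ of the $\mathfrak p'$, so $H\ll L$.

In $\Sigma_1$, substitute $x=\pi\pi'u$. In a nonzero term both $x/\pi$ and $x/\pi'$ are primitive, so $x$ is primitive. With inner products taken over $\mathcal X$, it follows that $\Sigma_1=\sum_{\pi\in I}\langle H,E_\pi S_\pi\beta_\pi\rangle$. Since $\sum_\pi\|\beta_\pi\|^2\ll X^2$,
$$|\Sigma_1|^2\ll X^2\sum_{\pi\in I}\|S_\pi^*E_\pi H\|^2.\tag{9}$$

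**Lemma 8.** *We have*
$$\sum_{\pi\in I}\|S_\pi^*E_\pi H\|^2=\sum_{\pi\in I}\frac{\|S_\pi^*H\|^2}{p+1}+O(X^2L^{7/5}Z^{-1/2}).$$

**Lemma 9.** *We have*
$$\sum_{\pi\in I}\frac{\|S_\pi^*H\|^2}{p+1}\ll X^2L^2Z^{-1}.$$

These lemmas and (9) give $\Sigma_1\ll X^2L^{7/10}Z^{-1/4}$. Proposition 7 then follows from (8).

## 5. Removing the divisibility condition: proof of Lemma 8

Let $R$ be the matrix with rows indexed by $\mathcal X$, columns indexed by $I'\times\mathcal Y$, and blocks $E_{\pi'}S_{\pi'}$. Its column sums are $O(1)$ and its row sums are $O(L)$. On $\mathcal X$ we have $H=R\mathbf b$, where $\mathbf b=(\beta_{\pi'})_{\pi'\in I'}$ has bounded entries and $\|\mathbf b\|^2\ll X^2$. Put
$$\mathcal A=\sum_{\pi\in I}R^*\Big(E_\pi S_\pi S_\pi^*E_\pi-\frac{S_\pi S_\pi^*}{p+1}\Big)R,\qquad\delta=L\sqrt{k/Z}.$$
We must prove that $\langle\mathcal A\mathbf b,\mathbf b\rangle\ll\delta X^2$.

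### Step 1. A covering graph

Let $\Gamma\subset K^\times$ be the group generated by $\mathcal C$. Its elements are units at all primes exceeding $k$. Join $(x,\rho)\in\mathcal X\times\Gamma$ to $(y,\rho')\in\mathcal Y\times\Gamma$ by a *$\pi$-edge* if
$$\rho\rho'\in\mathcal C,\qquad\ell(\rho x\cdot\rho'y)=p.$$
Give this edge the weight $Z^{-1}\psi_0(x/\pi Y)\psi_1(y/X)$, and discard edges of weight zero.

This defines lifts $\widetilde S_\pi$ and $\widetilde R$. They have the same row and column sums as $S_\pi$ and $R$. They and their adjoints act like the original matrices on functions independent of the $\Gamma$-coordinate. By Schur's test, $\|\widetilde S_\pi\|\ll1$ and $\|\widetilde R\|^2\ll L$.

Let $\xi=(\xi_\pi)_{\pi\in I}$ be any choice of lines $\xi_\pi\subset\mathcal O/p\mathcal O$. Let $E_\pi^\xi$ be the projection onto the vertices $(x,\rho)$ with $\rho x\bmod p\in\xi_\pi$.

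Suppose $(x_1,\rho_1)$ and $(x_2,\rho_2)$ have a common $\pi$-neighbour $(y,\rho')$. Modulo $p$, both $\rho_ix_i$ span the kernel of the nonzero linear form $\ell(\,\cdot\,\rho'y)$. Hence $E_\pi^\xi$ commutes with $\widetilde S_\pi\widetilde S_\pi^*$. It follows that the positive semidefinite matrix
$$M_\pi=\widetilde R^*E_\pi^\xi\widetilde S_\pi\widetilde S_\pi^*E_\pi^\xi\widetilde R$$
has average $\mathbb EM_\pi=(p+1)^{-1}\widetilde R^*\widetilde S_\pi\widetilde S_\pi^*\widetilde R$ over the $p+1$ choices of $\xi_\pi$. Put
$$\mathcal A_\xi=\sum_{\pi\in I}(M_\pi-\mathbb EM_\pi)=\sum_{\pi\in I}\widetilde R^*\Big(E_\pi^\xi-\frac1{p+1}\Big)\widetilde S_\pi\widetilde S_\pi^*\widetilde R.$$
For the true lines $\xi^0_\pi=\mathfrak p/p\mathcal O$, the matrix $\mathcal A_{\xi^0}$ lifts $\mathcal A$. Define
$$\mathcal T(\xi)=\sum_o\mathcal A_\xi^{2k}(o,o),$$
where $o=(\pi',y_0,1)$ runs over the $O(PX^2)$ indices with $\psi_1(y_0/X)\ne0$.

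### Step 2. The graph grows slowly

We claim that at most $B=e^{O(k)}$ indices $(\pi'',y,\rho')$ can be reached from a given $o$ along at most $8k$ edges.

The element $\rho'$ is a product of at most $8k$ factors $c^{\pm1}$. Its ideal involves only the $O(k/\log k)$ prime ideals above primes at most $k$, with exponents $O(k\log Z)$. There are $e^{O(k)}$ such ideals. Each has $O(k)$ generators that can occur, because the sum of the arguments of the factors is $O(k)$.

By (2), each edge satisfies $\arg c+\arg x+\arg y\ll P/X^2$. Thus $y_0$ and $\rho'$ determine $\arg y$ to within $O(kP/X^2)$. This leaves $O(kP)$ primitive elements $y$. There are $O(P)$ choices of $\pi''$, and $\log P\le k$. This proves the claim.

Now lift $\mathbf b$ to a function independent of the $\Gamma$-coordinate, and apply Cauchy–Schwarz to each row of $\mathcal A_{\xi^0}^k$. We obtain
$$\|\mathcal A^k\mathbf b\|^2\ll B\,\mathcal T(\xi^0).\tag{10}$$

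### Step 3. Random lines

For every $\xi$ and every $\pi\in I$, each column of $E_\pi^\xi\widetilde R$ has at most one nonzero entry.

To see this, consider the column $(\pi',y,\rho')$. By (7), the nonzero entries of $\widetilde R$ in this column correspond to distinct elements $w=\rho\rho'x\in\mathfrak c\Lambda$. They satisfy $\ell(wy)=p'$ and $|w|\ll ZX$. By (1), two of them differ by $ey^\vee$ with $0<|e|\ll Z$, so their determinant is $\pm ep'$. This is not divisible by $p$, since $p\ne p'$ and $p>|e|$. The corresponding elements $\rho x=w/\rho'$ therefore span different lines modulo $p$.

The entries are at most $1/Z$ and the row sums are $O(L)$. Schur's test gives
$$\|M_\pi\|\ll\|E_\pi^\xi\widetilde R\|^2\ll L/Z.$$

Choose the lines $\xi_\pi$ independently and uniformly. Compress each $M_\pi$ to the set of at most $B$ indices reachable from $o$. This set does not depend on $\xi$, and compression does not change $\mathcal A_\xi^{2k}(o,o)$. For the compressed matrices, positivity gives
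$$\Big\|\sum_\pi\mathbb E(M_\pi-\mathbb EM_\pi)^2\Big\|\ll\frac LZ\Big\|\sum_\pi\mathbb EM_\pi\Big\|\ll\frac{L^2}Z.$$
Since $Z\ge k$, inequality (5) gives $\mathbb E\mathcal A_\xi^{2k}(o,o)\le B(C\delta)^{2k}$. Summing over $o$,
$$\mathbb E\,\mathcal T(\xi)\le e^{O(k)}\delta^{2k}X^2.\tag{11}$$

### Step 4. The trace hardly depends on the lines

We show that, uniformly in $\xi$,
$$\mathcal T(\xi)=\mathcal T(\xi^0)+O(X^{7/4+o(1)}).\tag{12}$$
Expand $\mathcal T(\xi)$ as a sum over closed walks of length $8k$ starting at points $(y_0,1)$.

Each underlying lattice point $z$ of a walk can be completed to a basis $(z,z')$ of determinant $1$. The element $z'$ is unique up to adding integer multiples of $z$. With $\mu=\operatorname{Tr}z'/\operatorname{Tr}z$, we have $z'=\mu z+O(1/X)$. At the starting point, sum over all completions $\gamma=(y_0,y_0')$ with weight $\phi_0(\mu)$. Here $\phi_0$ is smooth, is supported in $[-1,1]$, and satisfies $\sum_{n\in\mathbb Z}\phi_0(\mu+n)=1$.

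The *type* of a walk with a chosen $\gamma$ consists of:

* the prime $\pi$ and the multiplier $c$ on each edge;
* the rational coordinates of each $\rho'y$ in the basis $(y_0,y_0')$;
* the rational coordinates of each $\rho x$ in the basis $(y_0^\vee,(y_0')^\vee)$.

**Only $Y^{o(1)}$ types occur.** At each later vertex, choose a completion with $|\mu|\le1$. For each edge, the four integers
$$\ell(cxy),\quad\ell(cxy'),\quad\ell(cx'y),\quad\ell(cx'y')$$
are $O(PZ)$ and form a nonsingular matrix. This matrix determines the coordinates of either of the bases $(\rho x,\rho x')$ and $(\rho'y,\rho'y')$ from those of the other. So there are $(PZ)^{O(k)}$ types. For the same reason, the coordinates in a type have size $(PZ)^{O(k)}$ and a common denominator of that size.

**The contribution of one type.** Fix a type that occurs, and let $\gamma$ range over all bases of $\Lambda'$ of determinant $1$. The $\Gamma$-coordinates are fixed. Each lattice point of the walk is a rational linear function of $\gamma$, with coefficients and common denominator of size $Y^{o(1)}$.

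The edge equations and the closing of the walk depend only on the type. So do integrality and primitivity at primes exceeding $k$. Apart from a constant factor at most $1$, the weight of $\gamma$ is therefore a product of four factors:

1. a smooth function of $\gamma/X$, formed from $\phi_0$ and the cutoffs, whose derivatives of order at most $4$ are $Y^{o(1)}$;
2. the conditions of integrality and coprimality to $W$ at primes at most $k$, which have a $k$-smooth modulus of size $Y^{o(1)}$;
3. the conditions $\mathfrak p'\mid x$, modulo $O(k)$ primes from $\nu(I')$;
4. the factors $\mathbf 1[\rho x\in\xi_\pi]-1/(p+1)$, modulo $O(k)$ primes from $\nu(I)$.

A harmless bump function makes the first factor compactly supported in $\mathbb R^4$. The other three have coprime moduli, whose product is $Q=Y^{o(1)}$.

Their mean over $\mathrm{SL}_2(\mathbb Z/Q)$ is independent of $\xi$. Indeed, by the Chinese remainder theorem it factors over primes. At $p\in\nu(I)$, it involves only whether the images under $\gamma$ of certain fixed vectors lie in a given line. Since $\mathrm{SL}_2(\mathbb F_p)$ is transitive on lines, that mean does not depend on the line.

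Apply Lemma 4 and sum over the types. This proves (12).

### Step 5. Conclusion

Since $\delta^{2k}=X^{o(1)}$, the error in (12) is smaller than $\delta^{2k}X^2$. Thus (10), (11) and (12) give
$$\|\mathcal A^k\mathbf b\|^2\le e^{O(k)}\delta^{2k}X^2.$$
As $\mathcal A$ is Hermitian, the spectral theorem and Hölder's inequality give
$$|\langle\mathcal A\mathbf b,\mathbf b\rangle|\le\|\mathbf b\|^{2-1/k}\|\mathcal A^k\mathbf b\|^{1/k}\ll\delta X^2.\qquad∎$$

## 6. Cancellation in narrow sectors

This is the only section that uses the uniformity of $\beta_2$. Put $\sigma=\varepsilon_0/4$.

**Lemma 10.** *If $|t|\le Y^\sigma$ and $J\subset[-Y^{2+\sigma},Y^{2+\sigma}]$ is an interval of length $Y^2$, then*
$$\int_J|\widehat H(t,m)|^2\,dm\ll X^4L^{-A}.$$

*Proof.* Since $H=\mathbf 1_{I'}*G$, the transform $\widehat H$ is a sum of at most $d^4$ products $\Pi\widehat G$, where $\Pi=\widehat{\mathbf 1_{I'}}\ll P$. Fix one product, and put
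$$\mathcal M=\{m\in J:|\Pi(t,m)|>PL^{-A}\}.$$
The function $G$ is bounded and supported on primitive elements of size $\asymp Y$. By (3), $\int_J|\widehat G|^2\ll Y^4$. This deals with $J\setminus\mathcal M$.

**The set $\mathcal M$ is small.** Let $i=\lceil2L/\log P\rceil$. Distinct multisets of $i$ elements of $I'$ have products that are not rational multiples of each other. This follows from unique factorization of ideals, since at most one prime ideal above each $p$ is used. By (2), the sums of their arguments are $(CP)^{-i}$-separated. Applying (3) to $\Pi^i$ gives $\int_J|\Pi|^{2i}\le i!\,(CP)^{2i}$, after increasing $C$. Hence
$$|\mathcal M|\le\exp(O(L^{9/10}\log L))=Y^{o(1)}.$$
It remains to prove
$$\int_{\mathcal M}|\widehat G(t,m)|^2\,dm\ll Y^4L^{-A}.\tag{13}$$

**Separating the variables.** We can afford any fixed power of $L$, so fix $c$ and the classes of $v_1,v_2$ modulo $d$. In the sum defining $\widehat G$, write $cxv=n+\omega$, where $v=v_1v_2$ and $n\asymp N_0:=ZY^2$.

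Put $Q=dW\nu(c)=Y^{o(1)}$. Since $(\nu(v),Q)=1$, the conditions
$$x\in\mathfrak d\mathfrak u,\qquad x\equiv x_0\ (d),\qquad(\nu(x),W)=1$$
are equivalent to $n+\omega\in v\mathfrak v^{-1}$ together with a condition on $n\bmod Q$. The latter depends on $v$ only through its fixed class modulo $d$. Let $g(n)$ be its indicator.

Insert a fixed smooth weight $\phi(n/N_0)$, compactly supported in $n>0$ and equal to $1$ on all terms. Then expand $\psi_0$, discarding frequencies above $Y^\sigma$ at negligible cost. This shifts $t$ and translates $\mathcal M$. By Minkowski's inequality, it suffices to prove the analogue of (13) for
$$\mathcal S(\tau)=\sum_{v_1,v_2}a_1(v_1)a_2(v_2)\sum_{\substack{w\in\mathfrak v_2^{-1}\\\ell(v_2w)=1}}\mathbf 1[\mathfrak p_1\mid w]\,g(n)\phi_\tau(n).$$
Here $n+\omega=v_2w$, the prime ideal $\mathfrak p_1=v_1\mathfrak v_1^{-1}$ has norm $p_1$, each $a_i$ is $\beta_i\overline{\chi_\tau}$ restricted to a class, and
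$$\phi_\tau(n)=\phi(n/N_0)\chi_\tau(n+\omega).$$
We have $t\ll Y^\sigma$, $m\ll Y^{2+\sigma}$ and $\arg(n+\omega)\asymp1/N_0$. Thus the derivative of $\phi_\tau$ of any fixed order $e$ is $O((Y^\sigma/N_0)^e)$.

**A Type II estimate.** Let $\mathcal S^\flat$ be the same sum with $\mathbf 1[\mathfrak p_1\mid w]$ replaced by $1/(p_1+1)$. Apply Cauchy–Schwarz in $v_2$ to $\mathcal S-\mathcal S^\flat$, with a cutoff at scale $T_2$, and open the square.

For given $v_2$, the variable $w$ runs through $O(ZT_1^2)$ consecutive terms of a progression (1). At most one in every $p_1$ consecutive terms is divisible by $\mathfrak p_1$. So each inner sum is $O(Z)$, and the pairs with $p_1=p_1'$ contribute $O(T_2^2T_1^2Z^2)$.

If $p_1\ne p_1'$, write $w'=w+hv_2^\vee$ and fix $h\ll ZT_1^2$. The sum over $(v_2,w)$ is a smoothly weighted sum over $\mathrm{SL}_2(\mathbb Z)$. Its arithmetic factor has modulus $Qp_1p_1'$. That factor has mean zero, because its component modulo $p_1$ is $\mathbf 1[\mathfrak p_1\mid w]-1/(p_1+1)$. Lemma 4 applies at scale $T_2$, with all its other parameters $T_1^{O(1)}$. Altogether, with absolute exponents,
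$$|\mathcal S-\mathcal S^\flat|^2\ll T_2^2\big(T_2^2T_1^2Z^2+T_1^{O(1)}T_2^{7/4}\big)\ll N_0^2/T_1^2,$$
provided $\varepsilon_0$ is small enough.

In $\mathcal S^\flat$, the element $v_2$ is primitive, and by (1) the integer $n$ runs through one class modulo $\nu(v_2)$. This modulus is coprime to $Q$. If $g_0$ is the mean of $g$, the sum over $n$ is therefore $g_0\nu(v_2)^{-1}\int\phi_\tau+O(QY^\sigma)$. Consequently
$$\mathcal S\ll N_0|D_1D_2|+N_0/T_1,\tag{14}$$
where
$$D_1=\sum_{v_1}\frac{a_1(v_1)}{p_1+1},\qquad D_2=\sum_{v_2\text{ primitive}}\frac{a_2(v_2)}{\nu(v_2)}.$$

**The two factors.** An imprimitive $v_2$ in the support of $\beta_2$ is divisible by a prime exceeding $\sqrt P$. Restoring these terms changes $D_2$ by $O(P^{-1/2})$. Expand the smooth weight $1/\nu(v_2)$ and use the uniformity of $\beta_2$. This gives $D_2\ll L^{-A}$.

For $D_1$ we use duality. For $\theta\in L^2(\mathcal M)$, Lemma 5 with a majorizing cutoff gives
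$$\begin{aligned}\sum_{v_1\sim T_1}\Big|\int_{\mathcal M}\theta(m)e^{\mathrm im\arg v_1}dm\Big|^2&\ll T_1^2\iint|\theta(m)\theta(m')|\big((1+|m-m'|)^{-2}+T_1^{-\delta'}\big)\,dm\,dm'\\&\ll T_1^2\|\theta\|_2^2\end{aligned}$$
for some $\delta'>0$, since $|\mathcal M|=Y^{o(1)}$. Hence $\int_{\mathcal M}|D_1|^2\ll1$. Now (14) proves (13). ∎

## 7. Proof of Lemma 9

If $H(x)\ne0$ and $x$ is imprimitive, then $x$ is divisible by some $p'\in\nu(I')$. It cannot then satisfy $\ell(cxy)=p$ with $\pi\in I$. We may therefore sum over all $x\in\Lambda$ in $S_\pi^*H$.

Expand $\psi_0(x/\pi Y)$, discarding frequencies above $Y^{\sigma/2}$. By Cauchy–Schwarz and positivity, it suffices to prove that, for $|\tau|\le Y^{\sigma/2}$,
$$\sum_{y\in\Lambda'\text{ primitive}}\psi_1(y/X)\sum_h\phi(h/P)\Big|\sum_{\substack{c\in\mathcal C,\ x\in\Lambda\\\ell(cxy)=h}}H(x)\chi_\tau(x)\Big|^2\ll X^2PZL^2.\tag{15}$$
Here $\phi\ge0$ is a fixed smooth function, compactly supported in $(0,\infty)$, with $\phi(p/P)=1$ for $\pi\in I$.

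Open the square. By (1) and (7), the terms with $c_1x_1=c_2x_2$ contribute $O(X^2PZL^2)$. In all other terms,
$$c_1x_1-c_2x_2=ey^\vee,\qquad0<|e|\ll Z.\tag{16}$$
There are $L^{O(1)}$ triples $(c_1,c_2,e)$. We show that each contributes $O(X^2PL^{-A})$.

Remove the primitivity of $y$ by Möbius inversion, writing $y\in e'\Lambda'$. If $y$ is $e_0$ times a primitive element, there are $O(P/e_0)$ possible values of $h$. For each, (1) leaves $O(Ze_0)$ possible $c_1x_1$. So every $y$ has $O(PZ)$ terms, and the divisors $e'>L^{A'}$ contribute $O(X^2PZL^{2-A'})$. Take $A'$ large enough to discard them.

For $e'\le L^{A'}$, equation (16) determines $y$ from $x_1,x_2$. The condition $y\in e'\Lambda'$ depends only on the classes of $x_1,x_2$ modulo $|e|e'$. Fix these classes, and put $\vartheta=\arg(c_1x_1)-\arg(c_2x_2)$. By (16), (2) and $X^2=PY^2$,
$$\frac hP=C\,\frac{|c_1c_2|}e\cdot\frac{|x_1x_2|}{X^2}\cdot\frac{\operatorname{sn}\vartheta}\vartheta\cdot Y^2\vartheta,$$
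with fixed $C\ne0$. On the support of $H(x_1)\overline{H(x_2)}$, we can therefore write
$$\psi_1(y/X)\phi(h/P)=\Omega(x_1/X,\ x_2/X,\ Y^2\vartheta).$$
Here $\Omega$ is smooth, is supported in a fixed compact set, and has derivatives of order $i$ bounded by $O_i(Z^{2i})$.

Expand $\Omega$ in the characters $\chi_{\tau_1}(x_1/X)\overline{\chi_{\tau_2}(x_2/X)}e^{\mathrm i\mu Y^2\vartheta}$. For every $i$, its transform is
$$\ll_i Z^{2i}(1+|\tau_1|+|\tau_2|+|\mu|)^{-i}.$$
Frequencies above $Y^{\sigma/2}$ are negligible. For the others, the sum over $x_1,x_2$ has absolute value
$$\big|\widehat H\big(\tau+\tau_1+(0,\mu Y^2)\big)\big|\cdot\big|\widehat H\big(\tau+\tau_2+(0,\mu Y^2)\big)\big|.$$
By Cauchy–Schwarz and Lemma 10, its integral over any unit interval of $\mu$ in this range is
$$\ll Y^{-2}X^4L^{-A}=X^2PL^{-A}.$$
Integrating against the transform, with $i=6$, costs only $O(Z^{12})$. This proves (15), and completes the proofs of Lemma 9 and Proposition 7. ∎

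## 8. Proof of Theorem 1

### Choice of lattices

We may assume $2a\Delta\mid q$. Indeed, a primitive quadratic has no odd fixed prime divisor, so $n_0$ lifts to a class modulo $aq$ with $(f(n_0),aq)=1$. Lift $b_1,\dots,b_{r-1}$ to reduced classes, and determine $b_r$ by the product condition.

Since $f$ is primitive, $\mathfrak a=a\mathbb Z+\omega\mathbb Z$ is an invertible ideal of norm $a$. Its elements with $\ell=1$ are the $an+\omega$, and $\nu(an+\omega)=f(n)$.

For $i<r$, Dirichlet's theorem gives a split prime ideal $\mathfrak q_i$ of norm $\equiv b_i\pmod q$. Put $\mathfrak b_i=\mathfrak q_i^{-1}$ and $x_i=1$. Put $\mathfrak b_r=\mathfrak a\mathfrak q_1\cdots\mathfrak q_{r-1}$, and choose $x_r\in\mathfrak b_r$ congruent to $an_0+\omega$ modulo $q\mathfrak a$. Then $\prod\mathfrak b_i=\mathfrak a$, and $\nu(x_i)\equiv b_i\pmod q$ for every $i$.

Suppose that $\pi_i\in\mathfrak b_i$ are primes with
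$$\pi_i\equiv x_i\ (q),\qquad\ell(\pi_1\cdots\pi_r)=1.\tag{17}$$
Then $\prod\pi_i=an+\omega$ with $n\equiv n_0\pmod q$, and $f(n)=\prod p_i$ with $p_i\equiv b_i\pmod q$. We count solutions of (17).

### Choice of sizes

Take $\varepsilon_0\le1/s$ small, and put
$$r_1=r-2s-4\ge48s+46,\qquad Z=k^{r_1/2},\qquad T=T_2/\sqrt P.$$
Choose $Y$ so that $ZY^2\asymp N$, with a sufficiently small implied upper constant.

Let $\psi$ be a cutoff equal to $1$ near $1$ and supported in $|\arg z|\le1/(100r)$. Divide the last $2s$ indices into two blocks of length $s$. Lemma 6 gives functions $\Theta_1,\Theta_1^\sharp$ and $\Theta_2,\Theta_2^\sharp$ at scale $T$, on the two product lattices $\mathfrak e_1$ and $\mathfrak e_2$. Fix a small $\eta>0$ such that $\Psi(z)\gg1$ when $|\log|z||\le2\eta$ and $|\arg z|\le2\eta$.

For $i\le r_1+4$, put
$$M_i=\begin{cases}k,&i\le r_1,\\P,&i=r_1+1,\ r_1+2,\\T_1^2,&i=r_1+3,\ r_1+4.\end{cases}$$
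Let $\mathcal Q_i$ be a maximal set of primes $\pi_i\in\mathfrak b_i$, with distinct values of $\nu$, such that
$$\pi_i\equiv x_i\ (q),\qquad|\arg\pi_i|\le\eta/r,\qquad2^{-i}M_i<\nu(\pi_i)\le2^{1-i}M_i.$$
By Hecke's theorem, $|\mathcal Q_i|\asymp M_i/\log M_i$.

Let $\kappa$ run over the products $\pi_1\cdots\pi_{r_1+4}$ with $\pi_i\in\mathcal Q_i$. They satisfy $|\kappa|\asymp U:=ZPT_1^2$, and their number is
$$\gg U^2L^{-11/5}(\log L)^{-r_1}.\tag{18}$$
Note that $UT^2=ZY^2$. Define
$$\mathcal N(F_1,F_2)=\sum_\kappa\sum_{\ell(\kappa uv)=1}F_1(u)F_2(v).$$

### Replacing the large primes by rough elements

Apply Proposition 7 with $\mathcal C=\mathcal Q_1\cdots\mathcal Q_{r_1}$, regarded as a subset of $\mathfrak c=\mathfrak a^{-1}\mathfrak b_1\cdots\mathfrak b_{r_1}$. The values $\nu(c)=ap_1\cdots p_{r_1}$ are distinct and $k$-smooth. Take
$$\mathcal P=\mathcal Q_{r_1+1},\quad\alpha=\mathbf 1_{\mathcal Q_{r_1+3}}*\Theta_1,\quad\beta_1=\mathbf 1_{\mathcal Q_{r_1+4}},\quad\beta_2=\mathbf 1_{\mathcal Q_{r_1+2}}*(\Theta_2-\Theta_2^\sharp).$$
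The support conditions hold by construction, and $\alpha$ is bounded. The function $\beta_2$ is bounded because its factor from $\mathcal Q_{r_1+2}$ is its only prime factor of norm below $e^{\sqrt L}$. It is uniform by Lemma 6, since the transform of a convolution factors after splitting into residue classes.

This bounds $\mathcal N(\Theta_1,\Theta_2-\Theta_2^\sharp)$. Interchanging the two blocks bounds $\mathcal N(\Theta_1-\Theta_1^\sharp,\Theta_2^\sharp)$ in the same way. Since $Z^{1/8}\asymp L^{r_1/20}$,
$$\mathcal N(\Theta_1,\Theta_2)=\mathcal N(\Theta_1^\sharp,\Theta_2^\sharp)+O(NL^{(7-r_1)/20}).\tag{19}$$

### The main term

Fix $\kappa$, and let $D=p_1\cdots p_{r_1+4}\asymp U^2$. Put $w=\kappa v$. We sieve the pairs
$$(u,w)\in\mathfrak e_1\times\mathfrak e_1^{-1},\qquad\ell(uw)=1,$$
weighted by $\Psi(u/T)\Psi(w/\kappa T)$.

Their total weight is $\gg T^2U$. Indeed, there are $\gg T^2$ primitive $u$ with $|\log|u/T||\le\eta$ and $|\arg u|\le\eta/2$. For each, (1) gives $\gg U$ elements $w=(n+\omega)/u$ with $\Psi(w/\kappa T)\gg1$.

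Let $u_*\ (q)$ and $v_*\ (q)$ be the classes supporting $\Theta_1^\sharp$ and $\Theta_2^\sharp$. We require that $v=w/\kappa$ lie in $\mathfrak e_2$, that $u$ and $v$ lie in these classes, and that both be rough. These are local conditions.

* At primes dividing $q$, they are conditions modulo the fixed number $aq$. They have the local solution $u=u_*$, $w=(an_0+\omega)/u_*$. So their density is $\gg1$.
* At $p_i\mid D$, it suffices to require $\mathfrak p_i\mid w$, $\mathfrak p_i^2\nmid w$ and $p_i\nmid\nu(u)$. The density is at least $(1-3/p_i)/(p_i+1)$.
* At any other $p\le e^{\sqrt L}$, we require $p\nmid\nu(u)\nu(w)$. This always holds if $p$ is inert. If $p$ splits, it fails with density at most $4/(p+1)$. That density is also less than $1$: take $u$ to be a local generator and $w=(n+\omega)/u$ with $p\nmid\operatorname{Nm}(n+\omega)$, which is possible as $p\ge3$.

Apply the fundamental lemma with level $T_1$. By Lemma 4, the total remainder is $O(T_1^{O(1)}T^{7/4})$, which is negligible when $\varepsilon_0$ is small. The sifted weight is therefore
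$$\gg T^2U\cdot D^{-1}\cdot(\sqrt L)^{-2}\asymp T^2U^{-1}L^{-1}.$$
Multiply by the two constants $C_Y\asymp L^{1/2-s}$, and sum over $\kappa$ using (18). This gives
$$\mathcal N(\Theta_1^\sharp,\Theta_2^\sharp)\gg NL^{-2s-11/5}(\log L)^{-r_1}.$$
Since $r_1-7\ge48s+39>40s+44$, this dominates the error in (19). Hence $\mathcal N(\Theta_1,\Theta_2)\gg NL^{-2s-3}$.

Each term of $\mathcal N(\Theta_1,\Theta_2)$ comes from solutions of (17) with $0<n\le N$ and all $p_i\le N^{1/s}$. Each $n$ is counted with total weight $O(1)$.

The first $r_1+4$ primes are distinct by construction. Any repetition therefore forces $p^2\mid f(n)$ for some $p\asymp T^{2/s}$. This happens for $O(NT^{-2/s}+T^2)$ integers $n\le N$, which is negligible. Theorem 1 follows. ∎

## 9. Proofs of the corollaries

Suppose first that $f$ has no fixed prime divisor. For any multiple $q$ of $2\Delta$, choose $n_0$ with $f(n_0)$ positive and coprime to $q$. Every prime factor of $f(n_0)$ splits in $K$. So $f(n_0)$ lies in
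$$\mathcal H=\{b\in(\mathbb Z/q)^\times:(\tfrac\Delta b)=1\}.$$

For general $f$, first divide by the content. A primitive quadratic has fixed divisor $1$ or $2$ [BS, Lemma 1]. In the second case, choose $n_1$ with $4\nmid f(n_1)$. Then $F(n)=f(n_1+4n)/2$ is an integral polynomial with odd values, no fixed prime divisor, and the same field $K$. Moreover $\varphi(f(n_1+4n))=\varphi(F(n))$. It therefore suffices to prove both corollaries when $f$ has no fixed prime divisor.

*Proof of Corollary 2.* Apply Theorem 1 with $b_1=f(n_0)$ and all other $b_i=1$. For (a), take $s=1$. For (b), take $s=1$ and $r=100,101$. For (c), take $s\ge1/\varepsilon$. ∎

*Proof of Corollary 3.* Let $h\nmid w_K$ and $q=2h|\Delta|$. Since $K$ does not contain the $h$-th roots of unity, the image of $\mathcal H$ modulo $h$ is nontrivial [BS, Lemma 2].

Every element of a nontrivial finite group is a product of either $100$ or $101$ nonidentity elements. For a group of order $2$ this is a matter of parity. In a larger group, every element is a product of any prescribed number, at least two, of nonidentity elements.

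We can thus write $f(n_0)=b_1\cdots b_r$ in $\mathcal H$, with $r\in\{100,101\}$ and no $b_i\equiv1\pmod h$. Theorem 1 gives infinitely many squarefree values $f(n)$ with at most $101$ prime factors, none of them $\equiv1\pmod h$. This proves (a).

For (b), let $p$ be any prime, and let $p^e$ be the exact power of $p$ dividing $w_K$. Take $h=p^{e+1}$. For the values just constructed, the exponent of $p$ in $\varphi(f(n))=\prod(p_i-1)$ is at most $101e$. Hence $\mathcal G(f)\mid w_K^{101}$. ∎
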